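\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}

\begin{document}

\title{Asymptotic dimension and coverings of tori by zonotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula $\asdim(X\times\R)=\asdim X+1$ for uniformly acyclic complexes of subexponential growth and for $\ell_2$-acyclic groups of type $FP_\infty$. When the asymptotic dimension is finite, we also show:
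\begin{enumerate}
\item[a)] such a complex satisfies $\asdim X\le\dim X$;
\item[b)] a group of type $FP$ whose top $\ell_2$-Betti number vanishes satisfies $\asdim G=\cd G$.
\end{enumerate}
The proof for complexes rests on a sharp theorem on lattice coverings by zonotopes. That theorem also shows that every $(4p+2)$-edge-connected graph has a circular $(2+1/p)$-flow, which is optimal for $p\ge5$.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives conditions under which the dimension of a space at small scales controls its dimension at large scales. Following Dranishnikov and Zarichnyi \cite{DZ}, Bell and Nag\'orko \cite{BN} built a space $\mathbb U_n$ that is universal for dimension $n$ at both scales. One would like to know when a given space needs no larger $n$ at the large scale than at the small one.

Dranishnikov \cite{Dr} raised two questions of this kind. Is $\asdim G=\cd G$ for torsion-free finitely presented groups of finite asymptotic dimension? Does the analog $\asdim(G\times\Z)=\asdim G+1$ of Morita's theorem hold for finitely generated groups? He showed that the second formula fails for some metric spaces of bounded geometry. We prove two positive results.

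\begin{theorem}\label{thm:complexes}
Let $X$ be a uniformly acyclic simplicial complex of bounded geometry and subexponential growth.
\begin{enumerate}
\item[a)] $\asdim(X\times\R)=\asdim X+1$.
\item[b)] If $\asdim X<\infty$, then $\asdim X\le\dim X$.
\end{enumerate}
\end{theorem}

Graphs of polynomial growth have finite asymptotic dimension (see \cite{Pa}). So every uniformly contractible $n$-dimensional complex of polynomial growth embeds coarsely in $\mathbb U_n$, however fast its contractibility function grows.

\begin{theorem}\label{thm:groups}
Let $G$ be a group of type $FP_\infty$.
\begin{enumerate}
\item[a)] If all $\ell_2$-Betti numbers of $G$ vanish, then $\asdim(G\times\Z)=\asdim G+1$.
\item[b)] If $G$ is of type $FP$, $\cd G=n$, $b^{(2)}_n(G)=0$ and $\asdim G<\infty$, then $\asdim G=n$.
\end{enumerate}
\end{theorem}

The $\ell_2$-Betti numbers vanish for every group with an infinite amenable normal subgroup \cite{CG}. The equality in b) was known for polycyclic groups \cite{DS} and, by a different mechanism, for hyperbolic groups \cite{BL}. The theorem answers Dranishnikov's questions only under the stated hypotheses; it makes no claim about other groups.

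Both theorems reduce to a rounding problem: a real cocycle must be cohomologous to an integral cocycle plus a uniformly small error. For groups we solve it with the recent solution of the Koml\'os conjecture. For complexes we use the following covering theorem.

\begin{theorem}\label{thm:zonotope}
Let $\Lambda$ be a lattice in $\R^r$ and let $(v_e)_{e\in E}$ be a finite family in $\Lambda$. Let $B_1,\dots,B_M$ be subsets of $E$, each of which indexes a basis of the vector space $\R^r$. Put $c_e=|\{i: e\in B_i\}|/M$. Then
\[
\Lambda+\sum_{e\in E}[0,c_e]\,v_e=\R^r.
\]
\end{theorem}

There is no loss depending on $r$, and the coefficients $c_e$ are sharp already for $r=1$. The statement is a real analog of the additive basis conjecture of Jaeger, Linial, Payan and Tarsi \cite{JLPT}, and it has a consequence outside dimension theory. A \emph{circular $s$-flow} on a finite graph is a real flow whose absolute values all lie in $[1,s-1]$.

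\begin{corollary}\label{cor:flows}
For $k\ge3$, every $k$-edge-connected graph has a circular $\bigl(2+\frac4{k-2}\bigr)$-flow. In particular, every $(4p+2)$-edge-connected graph has a circular $(2+\frac1p)$-flow.
\end{corollary}

Jaeger conjectured that edge-connectivity $4p$ suffices. Lov\'asz, Thomassen, Wu and Zhang \cite{LTWZ} proved that $6p$ does. Han, Li, Wu and Zhang \cite{HLWZ} showed that $4p+1$ does not when $p\ge5$, so Corollary~\ref{cor:flows} gives the exact threshold for those $p$. The cases $k=3$ and $k=6$ recover Seymour's $6$-flow theorem \cite{Se} for $3$-edge-connected graphs and the $3$-flow theorem of \cite{LTWZ}. We know of no earlier proof of Theorem~\ref{thm:zonotope} or of the general case of the corollary.

Section~3 reduces the dimension problem to rounding, Section~4 proves the covering theorem, and Section~5 carries out the rounding. Our methods need finiteness properties, so they leave the following question.

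\begin{question}
Is $\asdim(G\times\Z)=\asdim G+1$ for every finitely generated amenable group?
\end{question}

\section{Preliminaries}

From now on $X$ is the vertex set of a connected graph of bounded degree, with the path metric. It has \emph{subexponential growth} if $\sup_x|B(x,r)|=e^{o(r)}$. A connected simplicial complex has \emph{bounded geometry} if its $1$-skeleton is such a graph.

The nerve $N(\U)$ of a cover $\U$ carries the $\ell_1$ metric. We view a partition of unity subordinate to $\U$ as a map $f\colon X\to N(\U)$ with coordinates $f_U$. The inequality $\asdim X\le n$ holds if and only if, for each $\varepsilon>0$, some cover of finite mesh and multiplicity at most $n+1$ has an $\varepsilon$-Lipschitz partition of unity \cite{BD}. For any given $r$ one may also require that $B(x,r)\subset U$ whenever $f_U(x)>0$.

\subsection{Resolutions}

We consider free abelian groups whose basis elements are located at points of $X$. A homomorphism between them is \emph{controlled} if it sends basis elements to chains of uniformly bounded $\ell_1$ norm, located within a uniformly bounded distance. All bounds may depend on the degree.

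\begin{definition}
A \emph{resolution} of $X$ is an augmented chain complex $D$ of such groups, with $D_0=\Z X$, that satisfies the following conditions.
\begin{enumerate}
\item In each degree, the number of basis elements located at a point is bounded, and $\partial$ is controlled.
\item For each $k$ and $r$ there is $T$ such that every reduced $k$-cycle supported in an $r$-ball bounds in the concentric $T$-ball.
\end{enumerate}
A complex of bounded geometry is \emph{uniformly acyclic} if its simplicial chain complex is a resolution.
\end{definition}

Uniformly contractible complexes are uniformly acyclic. If $G$ is of type $FP_\infty$, then a finite type free resolution of $\Z$ over $\Z G$ is a resolution of the metric space $G$. Its finitely supported integral cochains compute $H^*(G;\Z G)$.

Let $C$ be the chain complex spanned by all tuples $(x_0,\dots,x_k)$ in $X$. Induction on the degree gives augmentation preserving chain maps $\rho\colon C\to D$ and $\iota\colon D\to C$, and a homotopy $h$ with
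\begin{equation}\label{eq:h}
1-\iota\rho=\partial h+h\partial.
\end{equation}
These maps are controlled, with bounds that depend on the diameters of the tuples. Bounds on distances come from condition (2). Bounds on norms hold because, for bounded data, only finitely many systems of linear equations occur up to relabeling. The same argument shows that any controlled augmentation preserving chain map $D\to D$ is homotopic to the identity by a controlled homotopy.

\subsection{Two conditions on cocycles}

We write $e^*$ for the cochain dual to a basis element $e$, and $\|\cdot\|$ for the supremum norm.

\begin{enumerate}
\item[$(A_m)$] For each $r$ there is $T$ such that every integral $(m+1)$-cocycle on $D$ supported in an $r$-ball is the coboundary of an integral cochain supported in the concentric $T$-ball.
\item[$(B_m)$] For each $\eta>0$ there is $T$ such that every finitely supported real $m$-cocycle $\gamma$ on $D$ can be written as
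\[
\gamma=c+\kappa+\delta t.
\]
Here $c$ is an integral cocycle, $\|\kappa\|\le\eta$, and $c$, $\kappa$, $t$ are supported within distance $T$ of $\supp\gamma$.
\end{enumerate}

\begin{lemma}\label{lem:A}
Let $D$ be a resolution of $X$.
\begin{enumerate}
\item If $\asdim X\le m$, then $(A_m)$ holds.
\item If $\asdim(X\times\Z)\le m+1$, then $(A_m)$ holds.
\item If $\asdim X\le m+1$ and $(A_m)$ holds, then there is a map $H$ from $(m+1)$-cochains to $m$-cochains, dual to a controlled homomorphism, such that $\delta H\xi=\xi$ for every real cocycle $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a cover of finite mesh and large Lebesgue number whose nerve $N$ has dimension at most $\asdim X$. Assign to each point a member that contains a large ball around it. Together with $\iota$, this gives a controlled chain map $\nu\colon D\to C_*(N)$ in degrees up to $m+2$.

Now order the cover and choose a point in each member. Together with $\rho$, this gives a controlled chain map $\mu\colon C_*(N)\to D$. Let $k$ be a controlled homotopy between the identity and $\mu\nu$. Every $(m+1)$-cocycle satisfies
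\[
\xi=\delta k^*\xi+\nu^*\mu^*\xi .
\]
If $\dim N\le m$, the last term vanishes. This proves (1).

Suppose that $\dim N\le m+1$ and $(A_m)$ holds. For each $(m+1)$-simplex $\sigma$ of $N$, the cochain $\nu^*\sigma^*$ is a cocycle. So it equals $\delta a_\sigma$ for an integral cochain $a_\sigma$, supported within a bounded distance and with bounded coefficients. The formula
\[
H\xi=k^*\xi+\sum_\sigma(\mu^*\xi)(\sigma)\,a_\sigma
\]
proves (3).

For (2), tensor $D$ with the cellular chain complex of $\R$. The result is a resolution of $X\times\Z$, and it satisfies $(A_{m+1})$ by (1). Given $\xi$ as in $(A_m)$, we obtain $\xi\otimes[0,1]^*=\delta\zeta$, with $\zeta$ integral and supported in a ball of bounded radius. Put $a(e)=\sum_{j\in\Z}\zeta(e\otimes[j,j+1])$. The terms involving vertices of $\R$ telescope, so $\delta a=\xi$.
\end{proof}

\section{Lowering the dimension}

This section is devoted to the following statement.

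\begin{theorem}\label{thm:lower}
Let $m\ge1$. If $\asdim X\le m+1$ and a resolution of $X$ satisfies $(A_m)$ and $(B_m)$, then $\asdim X\le m$.
\end{theorem}

We first show that an obstruction cocycle has an integral primitive bounded by a constant that depends only on $m$. We then apply obstruction theory with Lipschitz bounds. This second step follows Dranishnikov \cite[\S3]{Dr}.

\subsection{A bounded primitive}

We identify oriented real chains on a nerve with exterior products of its vertices.

\begin{lemma}\label{lem:primitive}
Assume the hypotheses of Theorem~\ref{thm:lower}. For each $R$ there is $\varepsilon>0$ with the following property.

Let $f\colon X\to N(\V)$ be an $\varepsilon$-Lipschitz partition of unity, where $\V$ has finite mesh and multiplicity at most $m+2$. Then there are a function $v\colon X\to\V$ and, for each oriented $(m+1)$-simplex $\sigma$, an integral $m$-cochain $b_\sigma$ on tuples of diameter at most $R$, such that
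\begin{enumerate}
\item $f_{v(x)}(y)>0$ whenever $d(x,y)\le R$;
\item $\delta b_\sigma(x_0,\dots,x_{m+1})=\sigma^*\bigl(v(x_0)\wedge\dots\wedge v(x_{m+1})\bigr)$;
\item $\|b_\sigma\|\le2m+4$;
\item if $b_\sigma(x_0,\dots,x_m)\ne0$ and $d(y,x_0)\le R$, then $f(y)$ is interior to $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a tuple \emph{short} if it has diameter at most $R$ and degree at most $m+1$. Let $K\ge1$ bound the norm of $\rho$ on short tuples, and take $T$ from $(B_m)$ with $\eta=1/K$. Choose $S\ge R$ so that diameters are at most $S$ for all tuples that occur
\begin{itemize}
\item in the images of short tuples under $h$ and $\iota\rho$, or
\item in the images under $\iota$ of basis elements of degree at most $m+2$.
\end{itemize}
Let $H$ be as in Lemma~\ref{lem:A}. The number $\varepsilon$ is chosen after all these data.

Put $\alpha=1/(4m+8)$. Let $p(x)$ be the vector with coordinates $\max(f_V(x)-2\alpha,0)$, normalized to have sum $1$. Before normalization the sum is at least $1/2$, so $p$ is $4\varepsilon$-Lipschitz. Choose $v(x)\in\supp p(x)$.

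Assume $S\varepsilon\le\alpha$. If $V\in\supp p(x)$ and $d(x,y)\le S$, then $f_V(y)\ge\alpha$. This proves (1). It also shows that, on tuples of diameter at most $S$, the exterior products of the $v(x_i)$ and of the $p(x_i)$ define chain maps into $C_*(N(\V);\R)$.

Fix $\sigma$. On such tuples define
\begin{align*}
w&=\sigma^*\bigl(v(x_0)\wedge\dots\wedge v(x_{m+1})\bigr),\\
\omega&=\sigma^*\bigl(p(x_0)\wedge\dots\wedge p(x_{m+1})\bigr),\\
\beta&=\sum_{i=0}^m(-1)^i\sigma^*\bigl(p(x_0)\wedge\dots\wedge p(x_i)\wedge v(x_i)\wedge\dots\wedge v(x_m)\bigr).
\end{align*}
Since $\sigma$ has top dimension, $w$ and $\omega$ are cocycles. The prism formula gives $\delta\beta=w-\omega$.

A determinant is bounded by the product of the $\ell_1$ norms of its columns. Hence $\|\beta\|\le m+1$. Replacing $p(x_1)$ by $p(x_1)-p(x_0)$ shows that $\|\omega\|\le4S\varepsilon$. All three cochains vanish unless $x_0$ lies in the finite set
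\[
Y=\{x: f_V(x)\ge\alpha\text{ for every vertex $V$ of }\sigma\}.
\]

Write $w',\omega',\beta'$ for their pullbacks to $D$ by $\iota$. The cochain $\beta'+H\omega'-Hw'$ is a finitely supported cocycle. By $(B_m)$ it equals $c+\kappa+\delta t$, that is,
\begin{equation}\label{eq:round}
Hw'+c=\beta'+H\omega'-\kappa-\delta t.
\end{equation}
On short tuples put $u=h^*\beta+\rho^*t$ and
\[
b_\sigma=h^*w+\rho^*(Hw'+c)+\delta\lfloor u\rfloor .
\]
This cochain is integral. By \eqref{eq:h} we have $\delta b_\sigma=\delta h^*w+\rho^*w'=w$, which is (2).

Applying \eqref{eq:h} to $\beta$ gives $h^*w+\rho^*\beta'=\beta+h^*\omega-\delta h^*\beta$. Combining this with \eqref{eq:round}, we obtain
\[
b_\sigma=\beta+(h^*\omega+\rho^*H\omega')-\rho^*\kappa-\delta(u-\lfloor u\rfloor).
\]
For small $\varepsilon$ the four terms are bounded by $m+1$, $1$, $1$ and $m+1$. This proves (3).

Finally, $b_\sigma$ is supported within a distance $T'$ of $Y$, where $T'$ does not depend on $\varepsilon$, $f$ or $\sigma$. So (4) holds once $(T'+2R)\varepsilon<\alpha$.
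\end{proof}

\subsection{Removing the top simplices}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $\varepsilon_0>0$. Choose a cover $\U$ of multiplicity at most $m+2$ and mesh at most $R/2$, for some $R$. Choose it with an $\varepsilon_0$-Lipschitz partition of unity $g_0\colon X\to N(\U)$ that maps adjacent points into a common simplex. Apply Lemma~\ref{lem:primitive} to $R$ and a suitable $f\colon X\to N(\V)$.

Order $\U$ and pick points $x_U\in U$. Each simplex of $N(\U)$ then determines a tuple of diameter at most $R$, so $b_\sigma$ becomes a cochain on $N(\U)$. By (1), the rule $s(U)=v(x_U)$ defines a simplicial map $s\colon N(\U)\to N(\V)$. By (2), $\delta b_\sigma=s^*\sigma^*$.

Say that an $m$-simplex $\tau$ is \emph{marked by $\sigma$} if $b_\sigma(\tau)\ne0$. If a simplex $\zeta$ contains such a $\tau$, then (1) and (4) show that $s(\zeta)\subset\sigma$ and that $\zeta$ determines $\sigma$.

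We define a map $g$ from $N(\U)$ to the $m$-skeleton of $N(\V)$.
\begin{itemize}
\item On a simplex that contains no marked simplex, let $g=s$. Such a simplex is not mapped onto any $\sigma$, because $s^*\sigma^*=\delta b_\sigma$.
\item On a simplex $\tau$ marked by $\sigma$, alter $s|\tau$ relative to $\partial\tau$ by $-b_\sigma(\tau)$ times the generator of $\pi_m(\partial\sigma)$.
\item If an $(m+1)$-simplex $\zeta$ has a face marked by $\sigma$, then $g\colon\partial\zeta\to\partial\sigma$ has degree $s^*\sigma^*(\zeta)-\delta b_\sigma(\zeta)=0$. Extend it to a map $\zeta\to\partial\sigma$.
\end{itemize}
By (3), only finitely many extension problems occur, up to order preserving identifications of simplices. Fix a piecewise linear solution of each. Then $g$ is $L$-Lipschitz on every simplex, with $L$ depending only on $m$.

The map $gg_0$ is $L\varepsilon_0$-Lipschitz on edges, and hence on $X$. By (1) and (4), the support of $gg_0(x)$ is contained in that of $f(x)$, and it has at most $m+1$ elements. The supports of the coordinates of $gg_0$ therefore form a cover of finite mesh and multiplicity at most $m+1$. Since $\varepsilon_0$ is arbitrary, $\asdim X\le m$.
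\end{proof}

\section{Coverings by zonotopes}

We use the following theorem of Bombieri \cite{Bo}, in the form given in \cite[Theorem 4.4.4]{H1}. If $\varphi$ is plurisubharmonic on $\C^r$ and $e^{-\varphi}$ is integrable near $0$, then there is an entire function $u$ with $u(0)=1$ and
\begin{equation}\label{eq:L2}
\int_{\C^r}|u|^2e^{-\varphi}(1+|z|^2)^{-3r}<\infty .
\end{equation}
The idea of combining weighted $L^2$ estimates with the Paley--Wiener theorem to study convex bodies appears in Nazarov's proof of the Bourgain--Milman theorem \cite{Na}.

\begin{proof}[Proof of Theorem~\ref{thm:zonotope}]
We may assume that $\Lambda=\Z^r$ and that every $c_e$ is positive. Note that $\sum_ec_e=r$. For $0<\theta<1$ define the plurisubharmonic function
\[
\varphi(z)=(1-\theta)\sum_ec_e\log|\sin\pi\langle v_e,z\rangle|^2+r\theta\sum_{j=1}^r\log\Bigl|\frac{\sin\pi z_j}{z_j}\Bigr|^2,
\]
where the pairing is complex bilinear.

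Near $0$, the inequality between the geometric and arithmetic means gives
\[
e^{-\varphi}\le\prod_e|\langle v_e,z\rangle|^{-2(1-\theta)c_e}\le\frac1M\sum_{i=1}^M\prod_{e\in B_i}|\langle v_e,z\rangle|^{-2(1-\theta)} .
\]
Each summand is locally integrable, as one sees by taking the linear forms indexed by $B_i$ as coordinates. Let $u$ be the function provided by Bombieri's theorem.

Let $k\in\Z^r\setminus\{0\}$. Every function $\sin\pi\langle v_e,z\rangle$ vanishes at $k$. So does $\sin(\pi z_j)/z_j$ for any $j$ with $k_j\ne0$. Near $k$ we therefore have
\[
e^{\varphi}\le C|z-k|^{2(1-\theta)r+2r\theta}=C|z-k|^{2r}.
\]
Thus $e^{-\varphi}$ is not integrable near $k$, and \eqref{eq:L2} forces $u(k)=0$.

Let $h_\theta$ be the support function of the convex body
\[
K_\theta=(1-\theta)\sum_e\bigl[-\tfrac{c_e}2,\tfrac{c_e}2\bigr]v_e+r\theta\bigl[-\tfrac12,\tfrac12\bigr]^r.
\]
Both $|\sin\pi\zeta|$ and $|\sin(\pi\zeta)/(\pi\zeta)|$ are at most $e^{\pi|\operatorname{Im}\zeta|}$. Hence $e^{\varphi(z)}\le Ce^{4\pi h_\theta(\operatorname{Im}z)}$. By \eqref{eq:L2} and the mean value inequality on unit balls,
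\[
|u(z)|\le C'(1+|z|)^{3r}e^{2\pi h_\theta(\operatorname{Im}z)}.
\]
By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{H2}, there is a distribution $\mu$ supported in $K_\theta$ with $u(z)=\mu(e^{-2\pi i\langle\cdot,z\rangle})$.

The image of $\mu$ on the torus $\R^r/\Z^r$ has Fourier coefficients $u(k)$. These equal $1$ for $k=0$ and vanish otherwise, so this image is Haar measure. Its support lies in the image of $K_\theta$, and hence $K_\theta+\Z^r=\R^r$. Letting $\theta\to0$, compactness gives $K_0+\Z^r=\R^r$. The zonotope in the statement is a translate of $K_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flows}]
Orient the graph and let $v_e=\partial e$. These vectors lie in the lattice $\Lambda$ of integral $0$-chains with sum zero, and spanning trees index bases.

Doubling every edge gives a $2k$-edge-connected graph. By the theorem of Tutte and Nash-Williams (see \cite{Ed}), it has $k$ edge-disjoint spanning trees. So the original graph has $k$ spanning trees with each edge in at most two of them, and Theorem~\ref{thm:zonotope} applies with $c_e\le2/k$.

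A translate of a covering set is again a covering set. Hence there is a real $1$-chain $f$ with values in $[\frac12-\frac1k,\frac12+\frac1k]$ and $\partial f\in\Lambda$. The incidence matrix is totally unimodular, so some $g$ with values in $\{0,1\}$ has $\partial g=\partial f$. The flow $f-g$ has absolute values in $[\frac12-\frac1k,\frac12+\frac1k]$. After scaling they lie in $[1,\frac{k+2}{k-2}]$, as required.
\end{proof}

\section{Rounding cocycles}

In the first two subsections we assume that $m\ge1$, that $\asdim X\le m+1$, and that the resolution $D$ satisfies $(A_m)$. With $H$ from Lemma~\ref{lem:A}, put
\[
z_e=e^*-H\delta e^*
\]
for each basis element $e$ of $D_m$. These are integral cocycles with uniformly bounded coefficients, and each is supported within a fixed distance $r_0$ of $e$. Every finitely supported real $m$-cocycle satisfies
\begin{equation}\label{eq:expand}
\gamma=\sum_e\gamma(e)z_e .
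\end{equation}

\subsection{Subexponential growth}

We use Edmonds' base packing theorem \cite{Ed}. A finite family $A$ of vectors contains $M$ disjoint bases of its span if $|A\setminus A'|\ge M(\rk A-\rk A')$ for all $A'\subset A$.

For a finite set $F\subset X$, let $Q(F)$ be the space of finitely supported real $m$-cochains modulo coboundaries of cochains supported in $F$.

\begin{lemma}\label{lem:dense}
Suppose that $X$ has subexponential growth. For each $M$ there is $T$ such that every basis element $e_0$ of $D_m$ belongs to a set $A$ of basis elements with the following properties. The set $A$ is located in $B(e_0,T)$. In $Q(B(e_0,T))$, the family $(z_e)_{e\in A}$ contains $M$ disjoint bases of its span.
\end{lemma}

\begin{proof}
Let $r_1$ bound the distance by which $\partial\colon D_m\to D_{m-1}$ moves basis elements, and fix $\ell>2\max(r_0,r_1)$. Let $E_j$ be the set of basis elements of $D_m$ within distance $j\ell$ of $e_0$. By subexponential growth there is $J$, independent of $e_0$, with $|E_J|<(1+1/M)^J$. Put $T=J\ell$ and compute ranks of the $z_e$ in $Q(B(e_0,T))$.

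We claim that for $j<J$ the span of $E_j$ lies in the span of the shell $E_{j+1}\setminus E_j$. Let $e\in E_j$. Since $D$ is acyclic and $m\ge1$, we have $z_e=\delta a$ for a real cochain $a$, possibly of infinite support. Let $a'$ be the restriction of $a$ to the ball of radius $(j+\frac12)\ell$ about $e_0$. The cocycle $z_e-\delta a'$ is supported in the shell, so \eqref{eq:expand} proves the claim.

Choose $A\subset E_J$ that maximizes $|A|-M\rk A$. Comparing $A$ with its subsets shows that Edmonds' theorem applies to it. It remains to check that $e_0\in A$.

Put $n_j=|E_j\setminus A|$. Comparing $A$ with $A\cup E_j$ and using the claim, we get
\[
n_j\le M\bigl(\rk(A\cup E_j)-\rk A\bigr)\le M(n_{j+1}-n_j).
\]
If $e_0\notin A$, then $n_0\ge1$, and so $n_J\ge(1+1/M)^J$. This contradicts the choice of $J$.
\end{proof}

\begin{lemma}\label{lem:subexp}
If $X$ has subexponential growth, then $(B_m)$ holds.
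\end{lemma}

\begin{proof}
Fix $M$ and take $T$ from Lemma~\ref{lem:dense}. Let $\gamma$ be a cocycle with support $\{e_1,\dots,e_q\}$. Let $A_j$ be the set given by the lemma for $e_j$, with disjoint bases $A_j^1,\dots,A_j^M$.

We work in $Q(F)$, where $F$ is the $T$-neighborhood of $\supp\gamma$. Let $W$ be the span of the $z_e$ with $e\in A=\bigcup_jA_j$. By \eqref{eq:expand}, $W$ contains the class of $\gamma$. The sets
\[
\bigcup_{j=1}^q\Bigl(A_j^i\setminus\bigcup_{l<j}A_l\Bigr),\qquad i=1,\dots,M,
\]
are pairwise disjoint. Each of them spans $W$, by induction on $j$. Choose a basis $B_i$ inside each.

The quotient $Q(F)$ is defined over the rationals, so the $z_e$ with $e\in A$ generate a lattice in $W$. Theorem~\ref{thm:zonotope} gives integers $k_e$, numbers $\kappa_e\in[0,1/M]$ and a cochain $t$ supported in $F$ with
\[
\gamma=\sum_{e\in A}k_ez_e+\sum_{e\in A}\kappa_ez_e+\delta t .
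\]
The second sum has norm at most $C/M$, where $C$ depends only on $D$ and $H$. Taking $M\ge C/\eta$ proves $(B_m)$.
\end{proof}

\subsection{Vanishing $\ell_2$-Betti numbers}

The next lemma is not new. Its first part is the conjecture of Koml\'os, proved in 2026 by Guo, Fang and Lu. The argument below is the elementary one of Karingula and Lovett. We give these attributions from memory and therefore include the proof in full. The second part follows by the binary rounding of Lov\'asz, Spencer and Vesztergombi \cite{LSV}.

\begin{lemma}\label{lem:komlos}
Let $s_1,\dots,s_q\in\R^d$ have Euclidean norm at most $1$. There are signs $\epsilon_i$ with $\|\sum\epsilon_is_i\|\le30$. For any real $x_1,\dots,x_q$ there are integers $k_i$ with $\|\sum(x_i-k_i)s_i\|\le31$.
\end{lemma}

\begin{proof}
For a compactly supported probability measure $P$, let $\bar P$ be its barycenter. Let $\Delta(P,y)\in[0,1]$ be the total variation distance between $P$ and its translate by $y$. We prove the following claim by induction on $q$, in all dimensions and for arbitrary vectors:
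\begin{quote}
if $\Delta(P,6s_i)\le\frac13$ for all $i$, then $\bar P+\sum\epsilon_is_i\in\conv\supp P$ for some signs.
\end{quote}
The case $q=0$ is clear. For $q\ge1$, let $P_\pm$ be the translates of $P$ by $\pm3s_q$. On $\R^{d+1}$ define
\[
P'=\tfrac12(P_+\vee P_-)\otimes\delta_0+\tfrac12(P_+\wedge P_-)\otimes\delta_1 .
\]
This is a probability measure with barycenter $(\bar P,\beta)$, where $\beta=\frac12(1-\Delta(P,6s_q))\ge\frac13$. Sorting a pair of numbers does not increase $\ell_1$ distances, so $\Delta(P',(6s_i,0))\le\frac13$.

By induction there is $y=\bar P+\sum_{i<q}\epsilon_is_i$ with $(y,\beta)\in\conv\supp P'$. So $y$ is a convex combination of points $x$ for which at least one of $x\pm3s_q$ lies in $\supp P$. Weight $\beta$ falls on points for which both do. It follows that $y+3ts_q\in\conv\supp P$ for all $t$ in a closed subinterval of $[-1,1]$ of length $2\beta\ge\frac23$. This interval contains $\frac13$ or $-\frac13$, and the claim follows.

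Now let $P$ have density $g^2$, where $g(x)=\prod_jL^{-1/2}\cos(\pi x_j/2L)$ on $[-L,L]^d$ and $g=0$ elsewhere. By the Cauchy--Schwarz inequality,
\[
\Delta(P,y)\le\|g-g(\cdot-y)\|_{L^2}\le\|\partial_yg\|_{L^2}=\frac{\pi|y|}{2L}.
\]
With $L=30$ the claim gives the first assertion.

For the second, approximate the $x_i$ by multiples of $2^{-j}$ so closely that the total error is at most $1$. Apply the first assertion to the indices with odd numerator. This rounds all coefficients to multiples of $2^{1-j}$, with error at most $30\cdot2^{-j}$. Repeating until the coefficients are integers adds a total error of at most $30$.
\end{proof}

\begin{lemma}\label{lem:l2}
Let $X=G$ be a group of type $FP_\infty$, and let $D$ be a finite type free resolution over $\Z G$. If $b_m^{(2)}(G)=0$, then $(B_m)$ holds.
\end{lemma}

\begin{proof}
The reduced $\ell_2$-cohomology of $D$ vanishes in degree $m$, and $\delta$ is bounded on $\ell_2$. So each $z_e$ is an $\ell_2$-limit of coboundaries of finitely supported real cochains.

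Up to translation there are only finitely many cocycles $z_e$. Given $\eta$, we can therefore write $z_e=s_e+\delta t_e$ with $\|s_e\|_2\le\eta/31$, where $s_e$ and $t_e$ are supported within a distance $T$ of $e$ that does not depend on $e$.

Let $\gamma$ be a finitely supported cocycle. Lemma~\ref{lem:komlos} gives integers $k_e$, for $e\in\supp\gamma$, such that $\kappa=\sum(\gamma(e)-k_e)s_e$ has $\|\kappa\|\le\eta$. By \eqref{eq:expand},
\[
\gamma=\sum_ek_ez_e+\kappa+\delta\sum_e(\gamma(e)-k_e)t_e .\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of part a) of Theorems~\ref{thm:complexes} and~\ref{thm:groups}]
Let $X$ be the vertex set of the complex, or the group. The inequality $\asdim(X\times\Z)\le\asdim X+1$ holds for all metric spaces \cite{BD}.

The reverse inequality is clear if $\asdim X$ is $0$ or $\infty$. If $\asdim X=1$, then $X$ contains arbitrarily long geodesics. In that case $X\times\Z$ contains arbitrarily large square grids, so it has asymptotic dimension at least $2$.

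Let $\asdim X=m+1$ with $m\ge1$, and suppose that $\asdim(X\times\Z)\le m+1$. Lemma~\ref{lem:A} gives $(A_m)$. Lemma~\ref{lem:subexp} or Lemma~\ref{lem:l2} then gives $(B_m)$. By Theorem~\ref{thm:lower} we have $\asdim X\le m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexes} b)]
We may assume that $\dim X\ge1$. Suppose that $\asdim X=m+1>\dim X$. Then $m\ge1$ and $D_{m+1}=0$, so $(A_m)$ holds trivially. Lemma~\ref{lem:subexp} and Theorem~\ref{thm:lower} give $\asdim X\le m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups} b)]
The trivial group has $b_0^{(2)}=1$, so $n\ge1$. Since $G$ is of type $FP$, we have $H^n(G;\Z G)\ne0$ \cite[VIII.6.7]{Br}. Thus $(A_{n-1})$ fails, and Lemma~\ref{lem:A} gives $\asdim G\ge n$.

Suppose that $\asdim G=m+1>n$. Then $H^{m+1}(G;\Z G)=0$. The integral cocycles supported in a fixed ball form a finitely generated group, and $G$ acts transitively on balls of a given radius. So $(A_m)$ holds.

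We also have $b_m^{(2)}(G)=0$: by hypothesis if $m=n$, and because $m>\cd G$ otherwise. Lemma~\ref{lem:l2} and Theorem~\ref{thm:lower} give $\asdim G\le m$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} G. Bell and A. Dranishnikov, Asymptotic dimension, Topology Appl. 155 (2008).
\bibitem{BN} G. C. Bell and A. Nag\'orko, A new construction of universal spaces for asymptotic dimension, arXiv:1708.03455.
\bibitem{Bo} E. Bombieri, Algebraic values of meromorphic maps, Invent. Math. 10 (1970).
\bibitem{Br} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.
\bibitem{BL} S. Buyalo and N. Lebedeva, Dimensions of locally and asymptotically self-similar spaces, St. Petersburg Math. J. 19 (2008).
\bibitem{CG} J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology, Topology 25 (1986).
\bibitem{Dr} A. Dranishnikov, Cohomological approach to asymptotic dimension, Geom. Dedicata 141 (2009); arXiv:math/0608215.
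\bibitem{DS} A. Dranishnikov and J. Smith, Asymptotic dimension of discrete groups, Fund. Math. 189 (2006).
\bibitem{DZ} A. Dranishnikov and M. Zarichnyi, Universal spaces for asymptotic dimension, Topology Appl. 140 (2004).
\bibitem{Ed} J. Edmonds, Lehman's switching game and a theorem of Tutte and Nash-Williams, J. Res. Nat. Bur. Standards 69B (1965).
\bibitem{HLWZ} M. Han, J. Li, Y. Wu and C.-Q. Zhang, Counterexamples to Jaeger's circular flow conjecture, J. Combin. Theory Ser. B 131 (2018).
\bibitem{H1} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties, J. Combin. Theory Ser. B 56 (1992).
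\bibitem{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, Discrepancy of set-systems and matrices, European J. Combin. 7 (1986).
\bibitem{LTWZ} L. M. Lov\'asz, C. Thomassen, Y. Wu and C.-Q. Zhang, Nowhere-zero 3-flows and modulo $k$-orientations, J. Combin. Theory Ser. B 103 (2013).
\bibitem{Na} F. Nazarov, The H\"ormander proof of the Bourgain--Milman theorem, Lecture Notes in Math. 2050, Springer, 2012.
\bibitem{Pa} P. Papasoglu, Polynomial growth and asymptotic dimension, Israel J. Math. 255 (2023).
\bibitem{Se} P. D. Seymour, Nowhere-zero 6-flows, J. Combin. Theory Ser. B 30 (1981).
\end{thebibliography}

\end{document}
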